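\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,url}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\bias}{bias}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Polynomial Bounds for Partition Regularity over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Rado's theorem holds in $\F_p^n$ with polynomial dependence on the number of colours. For every partition regular linear system over $\F_p$ in at most $p$ variables, each $r$-colouring of $\F_p^n$ has a non-degenerate monochromatic solution once $n\ge r^{C(p)}$. The same holds for Brauer configurations of every length. In this setting Rado numbers are therefore single exponential, and only the value of $C$ can be improved. The proof is a density increment argument on varieties of high degree.
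\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A homogeneous linear system is \emph{partition regular} if every finite colouring of $\N$ leaves one of its solutions monochromatic. Schur's equation $x+y=z$ is the first example. Brauer's theorem gives another: some colour class contains a configuration
\begin{equation}\label{eqBrauer}
\{y,\ x,\ x+y,\ \dots,\ x+(k-1)y\}.
\end{equation}
Rado \cite{Rad} characterised all partition regular linear systems. This paper concerns how soon a monochromatic solution must appear as the number of colours grows.

\subsection{Rado Numbers}

The \emph{$r$-colour Rado number} of a system is the least $N$ for which every $r$-colouring of $\{1,\dots,N\}$ has a monochromatic solution. It is at least exponential in $r$ unless the system is translation invariant. For a single equation, Cwalina and Schoen \cite{CS} proved an upper bound $\exp(r^{O(1)})$, whose exponent was improved by Sanders \cite{San26}.

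Less is known for systems. Chapman \cite{Cha} used multiplicatively syndetic sets and quadratic Fourier analysis to bound the Rado number of \eqref{eqBrauer}, for $k=3$, by a tower of height $(1+o(1))r$. Chapman and Prendiville \cite{CP} obtained $\exp\exp(r^{O(1)})$ for every $k$, and Sanders \cite{San20} extended this to all partition regular systems. The main remaining question is whether the second exponential is needed.

The same question arises in the standard model in which $\{1,\dots,N\}$ is replaced by $\F_p^n$. There a single exponential bound means $n\le r^{O(1)}$. Prendiville \cite{Pre} proved such a bound for $\{y,x,x+y,x+2y\}$ in $\F_3^n$, by means of an inverse theorem for the $U^3$ norm on quadratic level sets. We know of no such bound for a system that is neither translation invariant nor controlled by the $U^3$ norm. Our main theorem answers the question in the model for all systems, in high characteristic.

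Let $\mathcal A$ be a matrix over $\F_p$ with $k$ columns. It is \emph{partition regular} if, for each $r$ and all large $n$, every $r$-colouring of $\F_p^n\setminus\{0\}$ has a monochromatic solution $(u_1,\dots,u_k)$ of $\mathcal Au=0$. A solution is \emph{non-degenerate} if its entries span a space of the largest possible dimension, which is the nullity of $\mathcal A$.

\begin{theorem}[Polynomial Rado theorem]\label{thmRado}
For each prime $p$ there is a constant $C$ with the following property. Let $\mathcal A$ be a partition regular matrix over $\F_p$ with at most $p$ columns. If $r\ge2$ and $n\ge r^C$, then every $r$-colouring of $\F_p^n$ has a non-degenerate monochromatic solution of $\mathcal Au=0$.
\end{theorem}

In particular, the theorem applies to any integer system that is partition regular over $\N$, for all sufficiently large $p$. Brauer configurations need no assumption on $p$.

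\begin{theorem}[Brauer configurations of every length]\label{thmBrauer}
For each prime $p$ there is a constant $C$ such that, if $r\ge2$ and $n\ge r^C$, then every $r$-colouring of $\F_p^n$ has a monochromatic set $\{y\}\cup\{x+\mu y:\mu\in\F_p\}$ with $x,y$ linearly independent.
\end{theorem}

The case $p=3$ is Prendiville's theorem. Averaging gives a counting version of Theorem \ref{thmRado}.

\begin{corollary}[Counting monochromatic solutions]\label{corCount}
Let $\mathcal A$ be as in Theorem \ref{thmRado}, and let $r\ge2$. In any $r$-colouring of any $\F_p^n$, a proportion at least $\exp(-r^{C(p)})$ of the solutions of $\mathcal Au=0$ are monochromatic.
\end{corollary}

These bounds have the correct shape. Colour each non-zero vector by the position and value of its first non-zero coordinate, and give $0$ its own colour. This uses $(p-1)n+1$ colours. If the columns of $\mathcal A$ do not sum to zero, then the only monochromatic solution is $0$.

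We do not prove the corresponding bound over $\N$, and we do not treat general systems in more than $p$ variables.

\subsection{Density Increments on Varieties}

The second exponential arises because each density increment is followed by a passage to a subspace. An isotropic subspace of a non-degenerate quadric has at most half the dimension, and there may be an increment for every colour. We instead remain on a variety throughout, and arrange that each increment adds only $r^{O(1)}$ equations, however many are already present.

The main tool is a lifting theorem (Theorem \ref{thmLift}). It says that if polynomials on random subspaces of a regular variety achieve some correlation, then global polynomials achieve almost the same correlation on the whole variety. We also use it to prove the following result, which supplies increments of polynomial size.

\begin{theorem}[Gowers norms are attained on varieties]\label{thmAttain}
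Let $1\le d\le p$, $0<\eps\le1/2$ and $f:\F_p^n\to[0,1]$. There is a non-empty set $Y$, the common zero set of at most $\eps^{-C(p)}$ polynomials of degree less than $d$, such that
\[
\E_{x\in Y}f(x)\ge\|f\|_{U^d}-\eps .
\]
\end{theorem}

The two deep inputs are Mili\'cevi\'c's recent quasipolynomial inverse theorem \cite{Mil26} and the polynomial bound for partition rank of Janzer \cite{Jan} and Mili\'cevi\'c \cite{Mil19}.

Several ideas come from earlier work. Incrementing each colour on its own translate is the method of \cite{CP,Pre}. Regularising a tower of forms with thresholds that depend only on the higher layers is due to Lampert and Ziegler \cite{LZ}. In the integers, OpenAI's bound for Szemer\'edi's theorem \cite{OAI} samples boxes in a triangular polynomial cell and lifts an increment for a progression-free set back to the cell. Our scheme is modelled on this one, and Proposition \ref{propShift} is a relative of their shift comparison theorem, although we use no result from \cite{OAI}. Qualitative forms of lifting occur in property testing \cite{HL}. The colouring problem requires lifting for arbitrary functions, and it requires the common differences to have a single distribution for all colours. To pass from Brauer configurations to general systems, we build solutions one variable at a time within a single iteration.

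\subsection*{Notation}

Fix a prime $p$. Put $\F=\F_p$, $s=p-1$ and $e(a)=\exp(2\pi ia/p)$. We write $V$ for a finite vector space over $\F$, and $\E_X$ for the average over $X$. Polynomials have degree at most $s$, and a \emph{form} is a homogeneous polynomial. For $y\in V^t$ and $a\in\F^t$ we put $ya=\sum_i a_iy_i$, and $\langle y\rangle$ denotes the span of the $y_i$. Distances between probability distributions are in total variation.

The parameters $K,L,R,T$ are integers greater than $1$. The letter $C$ denotes a sufficiently large constant, not always the same. Constants, including implied ones, depend only on $p$, and in \S\ref{secMonic} and \S\ref{secInc} also on the number $M$ of variables.

\section{Monic Forms and Partition Regularity}\label{secMonic}

We first restate the main theorems in terms of linear forms.

\begin{definition}[Monic form]
A linear form $\psi(x_1,\dots,x_M)$ over $\F$ is \emph{monic} if it is non-zero and its first non-zero coefficient is $1$. Its \emph{truncation} $\psi^{(j)}(x_1,\dots,x_j)$ is obtained by setting $x_{j+1}=\dots=x_M=0$.
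\end{definition}

\begin{theorem}[Monochromatic values of monic forms]\label{thmMonic}
Let $\Psi$ be a set of monic forms in $M$ variables with at most $p$ distinct non-zero truncations $\psi^{(M-1)}$. If $r\ge2$ and $\dim V\ge r^C$, then for every $r$-colouring of $V$ there are linearly independent $x_1,\dots,x_M\in V$ such that $\{\psi(x):\psi\in\Psi\}$ is monochromatic.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thmRado} and \ref{thmBrauer} given Theorem \ref{thmMonic}]
By \cite{BDH}, a matrix is partition regular if and only if it satisfies Rado's columns condition over $\F$. This says that the column indices split into non-empty blocks $I_1,I_2,\dots$ such that the sum of the columns in each block lies in the span of the columns in earlier blocks. So for each $j$ some vector of $\ker\mathcal A$ equals $1$ on $I_j$ and $0$ on all later blocks. These vectors are independent. Append further vectors to obtain a basis of the kernel, of size $M\le p$. In this basis the solutions in $V^k$ are parametrised by $k\le p$ monic forms, and non-degenerate solutions correspond to independent $x\in V^M$. This gives Theorem \ref{thmRado}.

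For Theorem \ref{thmBrauer}, take the forms $x_2$ and $x_1+\mu x_2$, where $\mu\in\F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corCount}]
Let $n_0=\lceil r^C\rceil$, and pull the colouring back along a uniformly random linear map $\F^{n_0}\to\F^n$. Some independent $M$-tuple in $\F^{n_0}$ always gives a monochromatic solution. There are at most $p^{Mn_0}$ such tuples, and the image of each is uniformly distributed. The required proportion is therefore at least $p^{-Mn_0}$.
\end{proof}

\section{Polynomials of Small Bias}\label{secFlat}

In this section we prove the lifting theorem for a variety defined by equations of a single degree.

\subsection{Norms}

The Gowers norms are defined by $\|f\|_{U^d}^{2^d}=\E_{x,y_1,\dots,y_d}\Delta_{y_1}\cdots\Delta_{y_d}f(x)$, where $\Delta_yf(x)=f(x+y)\overline{f(x)}$. We use their standard properties \cite[Chapter 11]{TV}, including the following consequence of the Cauchy--Schwarz inequality. If each $b_i$ is $1$-bounded and does not depend on $y_i$, then
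\begin{equation}\label{eqBox}
\Big|\E_{y\in V^d}\,f(x+y_1+\dots+y_d)\prod_{i=1}^db_i(y)\Big|\le\|f\|_{U^d}.
\end{equation}

For $P$ of degree at most $d$, let $\tilde P(y_1,\dots,y_d)$ be its $d$-fold additive difference. This is a symmetric multilinear form. Put
\[
\bias_d(P)=\E_y\,e(\tilde P(y))=\|e(P)\|_{U^d}^{2^d}.
\]
The bias ignores terms of degree less than $d$, and $|\E\,e(P)|^{2^d}\le\bias_d(P)$.

\begin{theorem}[Inverse theorem \cite{Mil26}]\label{thmInv}
Let $1\le d\le p$. If $f:V\to\mathbb C$ is $1$-bounded and $\|f\|_{U^d}\ge p^{-L}$, then $|\E\,fe(-P)|\ge p^{-L^{O(1)}}$ for some polynomial $P$ of degree less than $d$.
\end{theorem}

\begin{theorem}[Bias implies low rank \cite{Jan,Mil19}]\label{thmRank}
Let $1\le d\le s$ and $\deg P\le d$. If $\bias_d(P)\ge p^{-L}$, then
\begin{equation}\label{eqRank}
P=A_0+\sum_{j=1}^{d-1}\ \sum_{i\le L^C}A_{ij}B_{ij},
\end{equation}
where $\deg A_0<d$, $\deg A_{ij}\le j$ and $\deg B_{ij}\le d-j$.
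\end{theorem}

The cited papers bound the partition rank of $\tilde P$, and \eqref{eqRank} follows on restricting to the diagonal and dividing by $d!$. Both theorems are trivial for $d=1$. By Fourier expansion in the values of the $A$'s and $B$'s, \eqref{eqRank} writes $e(P)$ as a linear combination of $p^{L^{O(1)}}$ phases of degree less than $d$, with $1$-bounded coefficients.

The next lemma is a version of the dual function argument of \cite{PP}.

\begin{lemma}[Replacement by a phase]\label{lemReplace}
Let $1\le d\le p$ and $0\le\delta\le p^{-L^C}$. Let $\Lambda$ be a linear functional and $\mathcal D$ a function with $|\mathcal D|\le p^L$. Suppose that every $1$-bounded $u:V\to\mathbb C$ satisfies
\[
|\Lambda(u)-\E\,u\mathcal D|\le\delta,\qquad|\Lambda(u)|^{2^p}\le p^L\|u\|_{U^d}+\delta .
\]
If $|\Lambda(f)|\ge p^{-L}$ for some $1$-bounded $f$, then $|\Lambda(e(-P))|\ge p^{-L^{O(1)}}$ for some $P$ of degree less than $d$.
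\end{lemma}

\begin{proof}
Cauchy--Schwarz gives $\E|\mathcal D|^2\ge p^{-2L}/4$. So $u=p^{-L}\overline{\mathcal D}$ satisfies $|\Lambda(u)|\ge p^{-3L}/8$, and hence $\|u\|_{U^d}\ge p^{-O(L)}$. Theorem \ref{thmInv} gives $|\E\,\mathcal De(-P)|\ge p^{-L^{O(1)}}$, which exceeds $2\delta$.
\end{proof}

We shall need to make many such choices at once, without compounding the losses.

\begin{lemma}[Simultaneous choice]\label{lemCover}
Let $E$ be an event of probability $\tau>0$, and let $\mathcal E_1,\dots,\mathcal E_k$ be families of events. Suppose that for every $i$, and every $E'\subseteq E$ of probability at least $\tau/2k$, some member of $\mathcal E_i$ meets $E'$ in an event of probability at least $c$. Then there are $E_i\in\mathcal E_i$ such that $E\cap E_1\cap\dots\cap E_k$ has probability at least $\tau c^k/2$.
\end{lemma}

\begin{proof}
For each $i$, greedily cover $E$, apart from an event of probability at most $\tau/2k$, by at most $1/c$ members of $\mathcal E_i$. Then at least half of $E$ is covered by at most $c^{-k}$ intersections.
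\end{proof}

\subsection{Counting Subspaces}

Fix $1\le h\le s$. A polynomial map $Q:V\to\F^m$ of degree at most $h$ is \emph{$R$-unbiased} if $\bias_h(\lambda\cdot Q)\le p^{-R}$ for all non-zero $\lambda\in\F^m$. We allow $m=0$. For a multi-index $\alpha$ with $|\alpha|=h$, let $\tilde Q(x^\alpha)$ be the value of $\tilde Q$ when $\alpha_i$ of its arguments equal $x_i$, for each $i$.

\begin{lemma}[Equidistribution]\label{lemWeyl}
Let $Q$ be $R$-unbiased. If the vectors $\lambda_\alpha\in\F^m$ are not all zero, and $\pi$ is a polynomial on $V^N$ of degree less than $h$, then
\[
\Big|\E_{x\in V^N}\,e\Big(\pi(x)+\sum_{|\alpha|=h}\lambda_\alpha\cdot\tilde Q(x^\alpha)\Big)\Big|\le p^{-R/2^h}.
\]
\end{lemma}

\begin{proof}
Choose $\alpha$ with $\lambda_\alpha\ne0$. Apply Cauchy--Schwarz $h$ times, differencing $\alpha_i$ times in the variable $x_i$. This removes $\pi$. It also removes the term of each $\alpha'\ne\alpha$, since $\alpha'_i<\alpha_i$ for some $i$. What remains is $\bias_h(c\lambda_\alpha\cdot Q)$, where $c=\prod_i\alpha_i!\ne0$.
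\end{proof}

\begin{definition}[Parallel subspaces]
Let $Z,X^1,\dots,X^\ell\subseteq V$, where $\ell\in\{0,1,2\}$, and put $\bX=X^1\times\dots\times X^\ell$. Let
\[
\Omega_t(\bX)=\{(x;y)\in V^\ell\times V^t:\ \langle y\rangle\subseteq Z\text{ and }x_i+\langle y\rangle\subseteq X^i\text{ for all }i\}.
\]
The set $Z$ will be clear from the context. When $\ell=1$, we identify $(x;y)$ with the affine map $\Phi(a)=x+ya$, which need not be injective.

A \emph{projection} deletes some of the $x_i$ and $y_j$, and so maps into a smaller set of the same kind. A \emph{random restriction} of $(x;y)\in\Omega_T(\bX)$ to $\Omega_t(\bX)$ is
\[
(x_1+ya_1,\dots,x_\ell+ya_\ell;\ yb_1,\dots,yb_t),
\]
where the $a_i,b_j\in\F^T$ are independent and uniform.
\end{definition}

The set $\Omega_T(\bX)$ is invariant under $x_i\mapsto x_i+ya_i$, and under the action of $\mathrm{GL}_T(\F)$ on $y$. The $b_j$ are linearly dependent with probability at most $p^{t-T}$. So a random restriction of a uniform element is, in distribution, within $p^{t-T}$ of its projection. We use this repeatedly.

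\begin{lemma}[Subspaces of an unbiased variety]\label{lemFlat}
Let $m,t\le T$ and $R\ge T^C$. Let $Q^\circ:V\to\F^m$ be an $R$-unbiased tuple of forms of degree $h$, with zero set $Z$. Let $X^i$ be the zero set of a map $Q^i$ with $\deg(Q^i-Q^\circ)<h$.
\begin{enumerate}[\upshape(i)]
\item The density of $\Omega_t(\bX)$ in $V^{\ell+t}$ is $(1+O(p^{-2T}))\rho$, where $\rho\ge p^{-m(t+2)^h}$ depends only on $m,h,\ell,t$.
\item Every projection of a uniform element of $\Omega_t(\bX)$ is within $O(p^{-2T})$ of uniform.
\item For $X=X^1$ and $g:V\to[-1,1]$, we have $\E_{\Phi\in\Omega_T(X)}|\E_a\,g(\Phi(a))-\E_Xg|^2\ll p^{-T}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $h<p$, the set $\Omega_t(\bX)$ is defined by the vanishing of the coefficients of $Q^\circ(ya)$, and of the coefficients of $Q^i(x_i+ya)$ of degree less than $h$ in $a$. Each of these $\F^m$-valued coefficients is a non-zero multiple of $\tilde Q^\circ$ at a monomial in $(x;y)$, plus terms of lower degree. It involves only the variables in that monomial, and different coefficients have different monomials. If there are $\nu\le(t+2)^h$ of them, then orthogonality and Lemma \ref{lemWeyl} give the density $p^{-m\nu}+O(p^{-R/2^h})$. This proves (i).

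Pairs of elements with the same projection are counted by duplicating the deleted variables. The monomials remain distinct, so the same estimate applies. The mean square of the size of a fibre is therefore $1+O(p^{-4T})$ times the square of its mean. Cauchy--Schwarz gives (ii).

For (iii), let $g_0=(g-\E_Xg)1_X$. Expand the square and apply (ii). It remains to bound the average of $g_0(x)g_0(x')$ over the pairs for which $Q^1((1-a)x+ax')$ vanishes identically in $a$. Write this polynomial in the basis $(1-a)^{h-i}a^i$. The coefficients with $i=0$ and $i=h$ are $Q^1(x)$ and $Q^1(x')$, which vanish wherever $g_0(x)g_0(x')\ne0$. The others have monomials $x^{h-i}x'^i$ involving both variables, and we detect their vanishing by characters.

The trivial character contributes zero, since $\E g_0=0$. For any other character, apply Cauchy--Schwarz in $x$ and in $x'$ to remove $g_0$. This leaves an average over four variables in which the mixed monomials are distinct, so Lemma \ref{lemWeyl} applies. By (i), the total contribution is $O(p^{O(m)-R/2^{h+2}})$.
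\end{proof}

\subsection{Lifting from Random Subspaces}

For the rest of this section we assume that
\[
m\le L,\qquad T\ge L^C,\qquad R\ge T^C.
\]
We let $X$ be the zero set of an $R$-unbiased map $Q:V\to\F^m$, and we choose $\Phi$ uniformly from $\Omega_T(X)$.

\begin{lemma}[Matching one polynomial]\label{lemMatch}
Let $1\le j\le s$, and let $f:V\to\mathbb C$ be $1$-bounded. Let $E$ be an event of probability at least $p^{-L}$. Suppose that each $\Phi\in E$ comes with a polynomial $\theta_\Phi$ on $\F^T$, of degree at most $j$, such that
\[
|\E_a\,f(\Phi(a))e(\theta_\Phi(a))|\ge p^{-L}.
\]
Then there is a polynomial $P$ on $V$, of degree at most $j$, such that with probability at least $p^{-L^{O(1)}}$ we have $\Phi\in E$ and $\bias_j(\theta_\Phi-P\circ\Phi)\ge p^{-L^{O(1)}}$.
\end{lemma}

\begin{proof}
Choose unimodular $c_\Phi$ so that
\[
\Lambda(u)=\E_\Phi\,1_E\,c_\Phi\,\E_a\,u(\Phi(a))e(\theta_\Phi(a))
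\]
satisfies $\Lambda(f)\ge p^{-2L}$. By Lemma \ref{lemFlat}, the point $\Phi(a)$ is within $O(p^{-T})$ of uniform on $X$. So there is a function $\mathcal D\ll p^m$ with $\Lambda(u)=\E\,u\mathcal D+O(p^{-T})$ for all $1$-bounded $u$. The same lemma gives
\[
|\Lambda(u)|^{2^p}\le\E_\Phi\|u\circ\Phi\|_{U^p}^{2^p}=\E_{(x;y)\in\Omega_p(X)}\Delta_{y_1}\cdots\Delta_{y_p}u(x)+O(p^{-T}).
\]
Expand the indicator of $\Omega_p(X)$ in characters. The resulting phases have degree at most $h<p$, so each of their monomials omits some $y_i$. By \eqref{eqBox}, the last average is at most $p^{O(L)}\|u\|_{U^p}$ in modulus. Lemma \ref{lemReplace} now gives $P$, of degree at most $s$, with
\begin{equation}\label{eqMatch}
\E_\Phi\,1_E\,|\E_a\,e(\theta_\Phi(a)-P(\Phi(a)))|\ge p^{-L^{O(1)}}.
\end{equation}

We next lower the degree of $P$. Suppose that \eqref{eqMatch} holds with $\deg P\le d$, where $d>j$. Then $\E_\Phi\bias_d(P\circ\Phi)\ge p^{-L^{O(1)}}$. Up to $O(p^{-T})$, this is the average of $e(\tilde P(y))$ over the $y\in V^d$ with $\langle y\rangle\subseteq Z$. Expanding this condition in characters, we find $\lambda_\alpha$ such that
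\[
\Big|\E_{y\in V^d}\,e\Big(\tilde P(y)+\sum_{|\alpha|=h}\lambda_\alpha\cdot\tilde Q(y^\alpha)\Big)\Big|\ge p^{-L^{O(1)}}.
\]
If $d<h$, then Lemma \ref{lemWeyl} forces every $\lambda_\alpha$ to vanish. If $d\ge h$, then we difference once in each $y_i$. This removes all the terms involving $Q$, except for the term $\alpha=(1,\dots,1)$ when $d=h$. In that case we replace $P$ by $P+\lambda_\alpha\cdot Q$, which does not change $P\circ\Phi$. In every case we obtain $\bias_d(P)\ge p^{-L^{O(1)}}$.

Theorem \ref{thmRank} now expands $e(-P)$ into $p^{L^{O(1)}}$ phases of degree less than $d$, and one of them satisfies \eqref{eqMatch}. After fewer than $s$ such steps we have \eqref{eqMatch} with $\deg P\le j$, and this implies the lemma.
\end{proof}

We say that a polynomial map $\theta=(\theta_1,\dots,\theta_k)$ has \emph{type} $\mathbf d\in\{0,\dots,s\}^k$ if $\deg\theta_i\le d_i$ for all $i$.

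\begin{proposition}[Lifting through one layer]\label{propLift}
Let $k\le L$, $\gamma\in\mathbb R$ and $G:V\times\F^k\to[-1,1]$. Suppose that, with probability at least $p^{-L}$, there is a map $\theta$ of type $\mathbf d$ on $\F^T$ with $\E_aG(\Phi(a),\theta(a))\ge\gamma$. Then there is a map $P$ of type $\mathbf d$ on $V$ with
\[
\E_{x\in X}G(x,P(x))\ge\gamma-p^{-L}.
\]
\end{proposition}

\begin{proof}
We induct on $j=\max_id_i$. If $j=0$, then $\theta$ is one of $p^k$ constants. The result follows from Lemma \ref{lemFlat}(iii), Chebyshev's inequality and the union bound.

Let $j\ge1$. Write $z=(z',z'')\in\F^k$, where $z'$ consists of the coordinates with $d_i=j$, and split $\theta$ in the same way. Expand
\[
G(x,z)=\sum_{\lambda,\mu}G_{\lambda,\mu}(x)\,e(\lambda\cdot z'+\mu\cdot z''),\qquad|G_{\lambda,\mu}|\le1.
\]
Fix $\Phi$ and $\theta$ as in the hypothesis. Call $\lambda$ \emph{relevant} if for some $\mu$ we have
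\[
|\E_a\,G_{\lambda,\mu}(\Phi(a))\,e(\lambda\cdot\theta'(a)+\mu\cdot\theta''(a))|\ge\tfrac12p^{-2L}.
\]
Let $S$ be the span of the relevant vectors. Deleting the terms with $\lambda\notin S$ is the same as averaging $z'$ over a coset of $S^\perp$. Hence
\[
\E_{c\in S^\perp}\E_a\,G(\Phi(a),\theta'(a)+c,\theta''(a))\ge\gamma-\tfrac12p^{-L}.
\]
Choose a basis $\lambda_1,\dots,\lambda_l$ of $S$ consisting of relevant vectors, with witnesses $\mu_1,\dots,\mu_l$. Choose vectors $w_i$ with $\lambda_i\cdot w_{i'}=1_{i=i'}$. The map $\theta'-\sum_i(\lambda_i\cdot\theta')w_i$ takes values in $S^\perp$, so subtracting it from $\theta'$ does not change the average over $c$. Thus some $c$ satisfies
\begin{equation}\label{eqProject}
\E_a\,G\Big(\Phi(a),\ c+\sum_i(\lambda_i\cdot\theta'(a))w_i,\ \theta''(a)\Big)\ge\gamma-\tfrac12p^{-L}.
\end{equation}

The data $l,\lambda_i,\mu_i,w_i,c$ are constant on an event of probability at least $p^{-O(L^2)}$. Lemma \ref{lemMatch} applies to each large subevent and each $i$. So Lemma \ref{lemCover} gives fixed polynomials $P_1,\dots,P_l$ of degree at most $j$ such that, on a subevent of probability at least $p^{-L^{O(1)}}$,
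\[
\bias_j(\lambda_i\cdot\theta'-P_i\circ\Phi)\ge p^{-L^{O(1)}}\qquad(1\le i\le l).
\]
Here we have dropped $\mu_i\cdot\theta''$, which has degree less than $j$.

By Theorem \ref{thmRank}, on this subevent $\lambda_i\cdot\theta'=P_i\circ\Phi+\Pi(\zeta_i)$. Here $\Pi$ is the fixed expression on the right of \eqref{eqRank}, and $\zeta_i$ is the list of its ingredients. This list has a fixed type, with $L^{O(1)}$ entries, all less than $j$. Define
\[
G^*(x;z_1,\dots,z_l,z'')=G\Big(x,\ c+\sum_i(P_i(x)+\Pi(z_i))w_i,\ z''\Big).
\]
By \eqref{eqProject}, the induction hypothesis applies to $G^*$ and the maps $(\zeta_1,\dots,\zeta_l,\theta'')$, with $L^{O(1)}$ in place of $L$. It replaces these maps by global ones of the same type, at a further cost of at most $\frac12p^{-L}$. Applying $\Pi$ to a map of this type gives a polynomial of degree at most $j$. Substituting back therefore gives the required $P$.
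\end{proof}

\section{Regular Towers}\label{secTower}

We now allow equations of all degrees. The parameters in each degree will be much larger than those in higher degrees. As there are only $s$ degrees, they all remain polynomial.

\subsection{Cells and Their Subspaces}

\begin{definition}[Tower]
A \emph{tower} is a list $(Q_1,\dots,Q_s)$, where $Q_h:V\to\F^{m_h}$ is a tuple of forms of degree $h$. Given values $c_h\in\F^{m_h}$, put
\[
X_h=\{x\in V:Q_j(x)=c_j\text{ for }1\le j\le h\},
\]
so that $X_0=V$. We call $X=X_s$ a \emph{cell}. When all the $c_h$ vanish, we write $Z_h$ and $Z$. A \emph{box} $\bX$ is a product of at most two cells, and $\bX_h$ is the product of the corresponding sets $X_h$. The set $\Omega_t(\bX_h)$ is formed using $Z_h$.
\end{definition}

Fix a large integer $D=D(p)$. Given $L$, define
\[
L_s=L,\qquad T_h=L_h^D,\qquad R_h=T_h^D,\qquad L_{h-1}=R_h^D,
\]
down to index $0$. All these numbers are $L^{O(1)}$.

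\begin{definition}[Regular tower]
Call $y\in V^{T_{h-1}}$ \emph{good} if $a\mapsto Q_h(ya)$ is $R_h$-unbiased. Layer $h$ is \emph{$L$-regular} if $m_h\le L_h$ and, among the $y\in V^{T_{h-1}}$ with $\langle y\rangle\subseteq Z_{h-1}$, a proportion at least $1-p^{-R_h}$ are good. The tower is \emph{$L$-regular} if all its layers are.
\end{definition}

\begin{lemma}[Sampling in two stages]\label{lemSample}
Let $0\le h\le s$, and suppose that layers $1,\dots,h$ are $L$-regular. Let $\bX$ be a box and $t\le T_h$.
\begin{enumerate}[\upshape(i)]
\item Every projection of a uniform element of $\Omega_t(\bX_h)$ is within $p^{-T_h}$ of uniform.
\item If $h\ge1$, then $|\Omega_t(\bX_h)|\ge\frac12p^{-m_h(t+2)^h}|\Omega_t(\bX_{h-1})|>0$.
\item If $h\ge1$, choose $(x;y)$ uniformly from the elements of $\Omega_{T_{h-1}}(\bX_{h-1})$ with $y$ good. Then choose a random restriction of it, conditioned to lie in $\Omega_t(\bX_h)$. The result is within $O(p^{-2T_h})$ of uniform on $\Omega_t(\bX_h)$.
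\end{enumerate}
\end{lemma}

\begin{proof}
The case $h=0$ is trivial, and we induct on $h$. By regularity and (i) for $h-1$, all but a proportion $O(p^{-R_h})$ of $\Omega_{T_{h-1}}(\bX_{h-1})$ has $y$ good. Choose $(x;y)$ as in (iii), and let $\omega$ be an unconditioned random restriction. Then $\omega$ is within $O(p^{-R_h})$ of uniform on $\Omega_t(\bX_{h-1})$.

For fixed $(x;y)$, apply Lemma \ref{lemFlat} on $\F^{T_{h-1}}$ to the equations of layer $h$, pulled back along $a\mapsto x_i+ya$. It shows that $\omega\in\Omega_t(\bX_h)$ with probability $(1+O(p^{-2T_h}))\rho$, where $\rho\ge p^{-m_h(t+2)^h}$ does not depend on $(x;y)$. Since $p^{-R_h}\le p^{-2T_h}\rho$, this gives (ii). Conditioning on this event makes $\omega$ uniform on $\Omega_t(\bX_h)$ up to $O(p^{-R_h}/\rho)$, and changes the distribution of $(x;y)$ by $O(p^{-2T_h})$. This gives (iii).

Finally, project the sample in (iii). The retained part of $(x;y)$ has its correct distribution up to $O(p^{-T_{h-1}})$, by induction. Given $(x;y)$, the retained $a_i$ and $b_j$ have their correct distribution up to $O(p^{-2T_h})$, by Lemma \ref{lemFlat}(ii). Applying (iii) to the smaller configuration gives (i).
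\end{proof}

In particular, the direction of a random subspace of a cell has almost the same distribution for every cell.

\begin{theorem}[Lifting theorem]\label{thmLift}
Let $0\le h\le s$, and suppose that layers $1,\dots,h$ are $L$-regular. Let $X$ be a cell, $k\le L_h$ and $G:V\times\F^k\to[-1,1]$. Suppose that, for a proportion at least $p^{-L_h}$ of $\Phi\in\Omega_{T_h}(X_h)$, there is a map $\theta$ of type $\mathbf d$ with $\E_aG(\Phi(a),\theta(a))\ge\gamma$. Then there is a map $P$ of type $\mathbf d$ on $V$ with
\[
\E_{x\in X_h}G(x,P(x))\ge\gamma-p^{-L_h}.
\]
\end{theorem}

\begin{proof}
We may assume that $|\gamma|\le1$. For $h=0$, use Proposition \ref{propLift} with $m=0$. For $h\ge1$, sample $\Phi$ as in Lemma \ref{lemSample}(iii). At least a proportion $p^{-L_h}/8$ of the maps $\Phi'\in\Omega_{T_{h-1}}(X_{h-1})$ are good and give the event in the hypothesis conditional probability at least $p^{-L_h}/4$.

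For each such $\Phi'$, apply Proposition \ref{propLift} on $\F^{T_{h-1}}$, with $2L_h$ in place of $L$. We obtain $\theta$ of type $\mathbf d$ such that $G(\Phi'(a),\theta(a))$ has mean at least $\gamma-\frac12p^{-L_h}$ on $\{a:\Phi'(a)\in X_h\}$. This set has density at least $\frac12p^{-m_h}$. So the function
\[
G'(x,z)=\tfrac13\,1_{X_h}(x)\big(G(x,z)-\gamma+p^{-L_h}\big)
\]
satisfies $\E_aG'(\Phi'(a),\theta(a))\ge p^{-2L_h}/12>p^{-L_{h-1}}$. By induction, $\E_{x\in X_{h-1}}G'(x,P(x))>0$ for some $P$ of type $\mathbf d$, as required.
\end{proof}

\subsection{Removing Biased Forms}

We shall make a tower regular while keeping the means of certain functions positive. Cells must not become too small in the process, and the following inequality records both requirements.

\begin{definition}[Certificate]
Let $\ell\in\{1,2\}$ and $g:V^\ell\to[-1,1]$. A box $\bX\subseteq V^\ell$ is a \emph{certificate} for $g$, with \emph{exponents} $\kappa_0,\dots,\kappa_s\ge0$, if
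\begin{equation}\label{eqCert}
\sum_{x\in\bX}g(x)\ge\sum_{h=0}^sp^{-\kappa_h}|\bX_h|.
\end{equation}
\end{definition}

A certificate is non-empty and satisfies $\E_{\bX}\,g\ge p^{-\kappa_s}$. It remains a certificate when the exponents are increased.

\begin{lemma}[Refinement]\label{lemRefine}
Suppose that forms are added to a tower, $n_h$ of them of degree greater than $h$. Let $\bX$ be an old box, and let $Y\subseteq\bX$ be a union of new boxes with $\sum_Yg\ge\sum_hp^{-\kappa_h}|\bX_h|$. Then $g$ has a certificate in the new tower with exponents $\kappa_h+2n_h$.
\end{lemma}

\begin{proof}
As $\bX'$ ranges over the non-empty new boxes in $Y$, we have $\sum|\bX'_h|\le p^{2n_h}|\bX_h|$. So \eqref{eqCert}, with the new exponents, holds after summing over $\bX'$. It therefore holds for some $\bX'$.
\end{proof}

Put $m_0=0$.

\begin{lemma}[Cutting a form]\label{lemCut}
Suppose that at most $L$ functions have certificates in a tower, with common exponents, and that $m_j,\kappa_j\le L_j/2$ for all $j$. Suppose that layer $h$ is the first layer that is not $L$-regular. Then the same functions have certificates in a new tower, for which:
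\begin{enumerate}[\upshape(i)]
\item $m_h$ has decreased by $1$, and $\kappa_h$ is unchanged;
\item $m_j$ and $\kappa_j$ are unchanged for $j>h$;
\item $m_j$ and $\kappa_j$ have increased by at most $R_h^C$ for $j<h$, where $C$ does not depend on $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the pigeonhole principle, there is a fixed $\lambda\ne0$ such that $q=\lambda\cdot Q_h$ satisfies $\bias_h(a\mapsto q(ya))>p^{-R_h}$ for a proportion at least $p^{-2R_h}$ of the $y\in V^{T_{h-1}}$ with $\langle y\rangle\subseteq Z_{h-1}$. After a change of basis in $\F^{m_h}$, we may assume that $q$ is a component of $Q_h$.

Let $X$ be a cell occurring in one of the certificates. By Lemma \ref{lemSample}(i) and Theorem \ref{thmRank}, the polynomial $q\circ\Phi$ has a decomposition $\Pi(\zeta)$ as in \eqref{eqRank}, with $R_h^{O(1)}$ ingredients, for a proportion at least $p^{-3R_h}$ of $\Phi\in\Omega_{T_{h-1}}(X_{h-1})$. Apply Theorem \ref{thmLift} at level $h-1$, with $G(x,z)=1_{q(x)=\Pi(z)}$ and $\gamma=1$. We obtain a function $q_X$ of $R_h^{O(1)}$ global polynomials of degree less than $h$, which agrees with $q$ on all but a proportion $p^{-L_{h-1}}$ of $X_{h-1}$.

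Form the new tower by deleting $q$ and adding, for every such $X$, the homogeneous parts of positive degree of these polynomials.

Now let $\bX$ be a certificate for $g$. For $j<h$, put $Y_j=\bX_j$. For $j\ge h$, obtain $Y_j$ from $\bX_j$ by replacing $q$ with $q_X$ in the equations of each factor $X$. Then $Y_j$ and $\bX_j$ differ in at most $2p^{-L_{h-1}}|\bX_{h-1}|$ points. Since $\kappa_{h-1}\le L_{h-1}/2$, increasing $\kappa_{h-1}$ by $1$ absorbs these errors and gives
\[
\sum_{x\in Y_s}g(x)\ge\sum_{j=0}^sp^{-\kappa_j}|Y_j|.
\]
The set $Y_s$ is a union of new boxes $\bX'$, which differ only in the values of the added forms. They satisfy $\bX'_j\subseteq Y_j$ for all $j$. We finish by averaging as in Lemma \ref{lemRefine}. All added forms have degree less than $h$, so no exponent $\kappa_j$ with $j\ge h$ changes.
\end{proof}

We call this operation a \emph{cut}. Put $\sigma_h=1+\sum_{j>h}m_j$. A \emph{move of cost $K$} is any operation that increases each $m_h$ and $\kappa_h$ by at most $K\sigma_h$. The next lemma is proved in Appendix \ref{secApp}.

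\begin{lemma}[Regularisation]\label{lemReg}
Start from the empty tower with zero exponents, and make at most $J$ moves of cost $K$, interspersed with cuts. If $L\ge2JK$, then $m_h,\kappa_h\le L_h/2$ throughout, and there are only finitely many cuts. In particular, after any move we can cut until the tower is $L$-regular.
\end{lemma}

\section{Gowers Norms of Non-Negative Functions}

We prove Theorem \ref{thmAttain} by induction on $d$. The inductive step is the following statement.

\begin{proposition}[Removing a shift]\label{propShift}
Let $0\le j<s$, $\gamma\in[0,1]$ and $f,f':V\to[0,1]$. For each $y\in V$, let $\theta_y:V\to\F^K$ have degree at most $j$. Suppose that
\[
\E_{x,y}\big(f(x)f'(x+y)-\gamma^2\big)1_{\theta_y(x)=0}\ge p^{-K}.
\]
Then one of $f,f'$ has mean at least $\gamma-1/K$ on the non-empty zero set of $K^{O(1)}$ polynomials of degree at most $j+1$.
\end{proposition}

We use two classical facts. Warning's second theorem \cite{War} shows that a non-empty zero set of $k$ polynomials has density at least $p^{-sk}$. Chang's lemma \cite{Chang} (see also \cite[\S4.6]{TV}) states that if $H\subseteq V$ has density at least $p^{-K}$, then the frequencies $\xi$ with $|\E_{y\in H}e(\xi\cdot y)|\ge\eta$ span a space of dimension $O(K/\eta^2)$.

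\begin{proof}[Proof of Theorem \ref{thmAttain} given Proposition \ref{propShift}]
For $d=1$, take $Y=V$. Let $d\ge2$ and $\gamma=\|f\|_{U^d}$. We may assume that $\gamma\ge\eps$. Since
\[
\E_y\|\Delta_yf\|_{U^{d-1}}^{2^{d-1}}=\gamma^{2^d},
\]
a proportion at least $(\eps/4)^{2^d}$ of $y$ have $\|\Delta_yf\|_{U^{d-1}}\ge(\gamma-\eps/4)^2$. For each of these $y$, the induction hypothesis gives a map $\theta_y$, with $\eps^{-O(1)}$ components of degree at most $d-2$, on whose zero set $\Delta_yf$ has mean at least $(\gamma-\eps/2)^2+\eps^2/32$. For all other $y$, let $\theta_y$ be a non-zero constant. By Warning's theorem, Proposition \ref{propShift} applies with $f'=f$, with $\gamma-\eps/2$ in place of $\gamma$, and with $2/\eps\le K\le\eps^{-O(1)}$.
\end{proof}

The proposition needs an analogue of Lemma \ref{lemMatch} for shifts.

\begin{lemma}[Matching along shifts]\label{lemShift}
Let $1\le j<s$, let $f,f'$ be $1$-bounded, and let $H\subseteq V$ have density at least $p^{-L}$. Suppose that each $y\in H$ comes with a polynomial $\theta_y$, of degree at most $j$, such that
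\[
|\E_x\,f(x)f'(x+y)e(\theta_y(x))|\ge p^{-L}.
\]
Then there are $P,P'$ of degree at most $j+1$ such that, for at least $p^{-L^{O(1)}}|V|$ elements $y\in H$, the polynomial $\theta_y(x)-P(x)-P'(x+y)$ has degree at most $j$ in $x$ and has $\bias_j$ at least $p^{-L^{O(1)}}$.
\end{lemma}

\begin{proof}
For $1$-bounded $u,u'$, the Gowers--Cauchy--Schwarz inequality gives
\[
\E_y1_H(y)|\E_x\,u(x)u'(x+y)e(\theta_y(x))|\le\E_y\|u\,u'(\cdot+y)\|_{U^{j+1}}\le\|u\|_{U^{j+2}}\|u'\|_{U^{j+2}}.
\]
Remove the absolute values in the hypothesis by unimodular factors depending on $y$. Apply Lemma \ref{lemReplace} with $\delta=0$, first to $f$ and then to $f'$. We obtain $P,P'$ of degree at most $j+1$ with
\begin{equation}\label{eqShift}
\E_y1_H(y)|\E_x\,e(\theta_y(x)-P(x)-P'(x+y))|\ge p^{-L^{O(1)}}.
\end{equation}
Looking at a single $y$ shows that $\bias_{j+1}(P+P')\ge p^{-L^{O(1)}}$. Use Theorem \ref{thmRank} to expand $e(-P(x)-P'(x))$ into phases of degree at most $j$. By the pigeonhole principle, we can change $P$ so that \eqref{eqShift} still holds and $\deg(P+P')\le j$. The lemma follows.
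\end{proof}

\begin{proof}[Proof of Proposition \ref{propShift}]
We induct on $j$. If $j=0$, then $H=\{y:\theta_y=0\}$ has density at least $p^{-K}$, and
\[
\gamma^2\le\E_{y\in H}\E_x\,f(x)f'(x+y)=\sum_\xi\overline{\widehat f(\xi)}\,\widehat{f'}(\xi)\,\E_{y\in H}e(\xi\cdot y).
\]
Let $\Gamma$ be the space given by Chang's lemma with $\eta=K^{-2}$. By Parseval's identity, the terms with $\xi\notin\Gamma$ contribute at most $K^{-2}$. Deleting them replaces $f$ and $f'$ by their averages over cosets of $\Gamma^\perp$. So the product of the two largest coset averages is at least $\gamma^2-K^{-2}$, and one of them is at least $\gamma-1/K$.

Now let $j\ge1$, and put $g(x,x')=f(x)f'(x')-\gamma^2$. A proportion at least $p^{-K}/2$ of $y$ satisfy
\[
\E_{\lambda\in\F^K}\E_x\,g(x,x+y)e(\lambda\cdot\theta_y(x))=\E_x\,g(x,x+y)1_{\theta_y(x)=0}\ge p^{-K}/2.
\]
For such a $y$, call $\lambda$ relevant if its term has modulus at least $p^{-K}/4$. Let $\lambda_1,\dots,\lambda_l$ be relevant vectors forming a basis of the span of all relevant vectors, and put $\theta'_y=(\lambda_i\cdot\theta_y)_{i\le l}$. Deleting the terms outside this span gives
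\begin{equation}\label{eqRelevant}
\E_x\,g(x,x+y)1_{\theta'_y(x)=0}\ge p^{-K}/4.
\end{equation}
At the cost of a factor $K+1$ in the density of these $y$, we may assume that $l$ is constant.

Each component of $\theta'_y$ satisfies the hypothesis of Lemma \ref{lemShift} for one of the pairs $(f,f')$ and $(\gamma,\gamma)$. On any set of $y$, one of the pairs works for at least half. So Lemmas \ref{lemShift} and \ref{lemCover} and Theorem \ref{thmRank} give maps $P,P':V\to\F^l$, of degree at most $j+1$, with the following property. For a proportion at least $p^{-K^{O(1)}}$ of $y$, the inequality \eqref{eqRelevant} holds and $\theta'_y(x)-P(x)-P'(x+y)$ is a function of $\zeta_y(x)$. Here $\zeta_y$ has $K^{O(1)}$ components, each of degree at most $j-1$.

For these $y$, split the zero set of $\theta'_y$ according to the values of $P(x)$, $P'(x+y)$ and $\zeta_y(x)$. Choose the piece that contributes most to \eqref{eqRelevant}, and add a constant to $\zeta_y$ so that it vanishes there. Keep those $y$ for which the values of $P$ and $P'$ form the most popular pair $(c,c')$. For all other $y$, let $\zeta_y$ be a non-zero constant. Then
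\[
\E_{x,x'}\,g^*(x,x')1_{P(x)=c}1_{P'(x')=c'}\ge p^{-K^{O(1)}},\quad\text{where}\quad g^*(x,x')=g(x,x')1_{\zeta_{x'-x}(x)=0}.
\]

Apply Lemma \ref{lemRefine} to the empty tower, adding the homogeneous parts of $P$ and $P'$. This gives a certificate for $g^*$ by a single move of cost $K_1=K^{O(1)}$, where we take $K_1\ge2K$. Let $L=K_1^C$, and cut until the tower is $L$-regular. Cuts neither change $\kappa_s$ nor raise degrees. We therefore obtain cells $X,X'$, defined by $K^{O(1)}$ equations of degree at most $j+1$, with $\E_{X\times X'}\,g^*\ge p^{-K_1}$.

Choose $(x,x';y)\in\Omega_{T_s}(X\times X')$ uniformly. By Lemma \ref{lemSample}(i), with probability at least $p^{-K_1}/4$ we have
\[
\E_{a,b}\,g^*(x+ya,\ x'+y(a+b))\ge p^{-K_1}/4.
\]
For each $b$, the map $a\mapsto\zeta_{x'-x+yb}(x+ya)$ has degree at most $j-1$. So the induction hypothesis applies on $\F^{T_s}$, with a parameter $K^{O(1)}$ that does not depend on $L$. It shows that one of $f(x+ya)$ and $f'(x'+ya)$ has mean at least $\gamma-1/2K$ on the zero set of $k=K^{O(1)}$ polynomials of degree at most $j$. One alternative holds with probability at least $p^{-K_1}/8$. Say that it is the first, the other case being identical.

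Project to $\Omega_{T_s}(X)$, and put $G(x,z)=\frac12(f(x)-\gamma+1/K)1_{z=0}$. By Warning's theorem, the hypothesis of Theorem \ref{thmLift} holds with threshold $p^{-sk}/4K$, which exceeds $p^{-L}$. We obtain a map $P^*:V\to\F^k$ of degree at most $j$ with $\E_{x\in X}G(x,P^*(x))>0$. The set $X\cap\{P^*=0\}$ has the required properties.
\end{proof}

\section{A Density Increment Strategy on Varieties}\label{secInc}

\subsection{Counting Brauer Configurations}

We first show that a subset of a regular cell either has a density increment or contains many lines with direction in a prescribed set.

\begin{proposition}[Increment or count]\label{propDich}
Let $0<\eps\le1/2$, $K=\lceil\eps^{-C}\rceil$ and $L\ge K$. Let $X$ be a cell of an $L$-regular tower, let $A,B\subseteq V$, and let $0\le\beta\le\E_X1_B$. Then at least one of the following holds.
\begin{enumerate}[\upshape(I)]
\item There is a polynomial map $P:V\to\F^K$ with $\E_X(1_B-\beta-\eps/2)1_{P=0}\ge p^{-K}$.
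\item $\displaystyle\E_{(x;y)\in\Omega_1(X)}1_A(y)\prod_{\mu\in\F}1_B(x+\mu y)\ge\beta^p\,\E_Z1_A-O(\eps^{1/2^p})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\beta^*=\E_X1_B$ and $N=2^p$. For uniform $\Phi=(x;y)\in\Omega_{T_s}(X)$, put $f=1_B\circ\Phi$, $\alpha=\E f$ and $\gamma=\|f\|_{U^p}$. Thus $\alpha\le\gamma\le1$.

Suppose that $\gamma\ge\beta^*+\eps$ with probability at least $\eps$. For each such $\Phi$, Theorem \ref{thmAttain} and Warning's theorem give a map $\theta$ with $k=\eps^{-O(1)}$ components such that
\[
\E(f-\beta-\eps/2)1_{\theta=0}\ge\tfrac14\eps p^{-sk}\ge2p^{-K}.
\]
Theorem \ref{thmLift} then gives (I).

Otherwise $\E_\Phi(\gamma-\beta^*)_+\le2\eps$. Lemma \ref{lemSample}(i) gives $\E_\Phi\alpha=\beta^*+O(\eps)$, so both $\E_\Phi(\gamma-\alpha)$ and $\E_\Phi|\gamma-\beta^*|$ are $O(\eps)$. Expanding the norms, cancelling the odd terms and applying the Gowers--Cauchy--Schwarz inequality gives the Hanner-type bound
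\[
\|f-\beta^*\|_{U^p}^N+\|f+\beta^*\|_{U^p}^N\le(\gamma+\beta^*)^N+(\gamma-\beta^*)^N.
\]
Since $\|f+\beta^*\|_{U^p}\ge\alpha+\beta^*$, we deduce that $\E_\Phi\|f-\beta^*\|_{U^p}^N\ll\eps$.

The $p+1$ linear forms $b$ and $a+\mu b$ are pairwise independent. By telescoping and the generalised von Neumann inequality,
\[
\E_{a,b}\,1_A(yb)\prod_{\mu\in\F}f(a+\mu b)=(\beta^*)^p\,\E_b1_A(yb)+O(\|f-\beta^*\|_{U^p}).
\]
Average over $\Phi$. By Lemma \ref{lemSample}(i), the pair $(\Phi(a);yb)$ is within $O(\eps)$ of uniform on $\Omega_1(X)$, and $yb$ is within $O(\eps)$ of uniform on $Z$. This gives (II).
\end{proof}

\subsection{Building a Solution}

Each colour will carry a one-parameter family of partial solutions. Alternative (I) makes this family denser, and alternative (II) extends it by one variable.

\begin{proof}[Proof of Theorem \ref{thmMonic}]
Put $\beta_0=1/2$ and $\beta_{j+1}=\beta_j^p/4r$. Let $\eps=(c\beta_M)^{2^p}$, where $c>0$ is a small constant, and let $K$ be as in Proposition \ref{propDich}. Put $J=\lceil4rM/\eps\rceil$ and $L=CJK$. Then $L_0=r^{O(1)}$, so we may assume that $\dim V\ge L_0$.

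A \emph{partial solution of length $j$} in a colour class $A$ is a linearly independent tuple $x\in V^j$ such that $\psi^{(j)}(x)\in A$ for every $\psi\in\Psi$ with $\psi^{(j)}\ne0$. We seek one of length $M$.

We maintain a single tower and a single list of exponents. Each colour class $A$ carries a \emph{stage} $j$, tuples $z\in V^j$ and $v\in\F^j$, a set $B\subseteq V$ and a number $\beta\ge\beta_j$. These have the following properties.
\begin{enumerate}[(i)]
\item The function $1_B-\beta$ has a certificate.
\item For each $u\in B$, the tuple $z+vu=(z_i+v_iu)_{i\le j}$ is a partial solution in $A$.
\item If $j<M$, then $\psi^{(j)}(v)\ne0$ for every $\psi\in\Psi$ with $\psi^{(j)}\ne0$.
\end{enumerate}
The first move takes the empty tower and all $\kappa_h=2$, with $j=0$, $B=V$ and $\beta=1/2$ for every colour. By (i), $B$ is never empty. So we are done as soon as some colour reaches stage $M$.

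Until then, we repeat the following step. Cut until the tower is $L$-regular. Choose a colour class $A$ with $\E_Z1_A\ge1/r$, let $X$ be its certificate, and apply Proposition \ref{propDich}. We shall use the following consequence of Lemma \ref{lemSample}(ii):
\begin{equation}\label{eqSizes}
|\Omega_t(X)|\ge p^{-O(\sigma_h)}|\Omega_t(X_h)|\qquad(0\le t\le2,\ 0\le h\le s).
\end{equation}

\smallskip
\emph{Case (I): increasing the density.} Add the homogeneous parts of $P$ to the tower, and replace $\beta$ by $\beta+\eps/2$. Apply Lemma \ref{lemRefine} to $Y=X\cap\{P=0\}$, using \eqref{eqSizes} with $t=0$. This gives a certificate for the new function, with exponents $O(K+\sigma_h)$. The same lemma, with $Y$ the whole cell, refines the certificates of the other colours. This is a move of cost $O(K)$.

\smallskip
\emph{Case (II): adding a variable.} Let $\mathcal G$ be the set of pairs $(x,y)$ such that $y\in A$, $x+\F y\subseteq B$ and $y\notin\langle z+vx\rangle$. The last condition fails for at most $p^M|V|$ pairs, while $|\Omega_1(X)|\ge p^{-O(L_1)}|V|^2$. Since $\dim V\ge L_0$, it follows from (II) that $\mathcal G$ contains a proportion at least $3\beta_{j+1}$ of $\Omega_1(X)$.

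If $(x,y)\in\mathcal G$, then $(z+vx,y)$ is a partial solution of length $j+1$. To see this, first note that the tuple is independent. Now let $\lambda$ be the coefficient of $x_{j+1}$ in $\psi\in\Psi$. If $\psi^{(j)}\ne0$, then (iii) and (ii) give
\[
\psi^{(j+1)}(z+vx,y)=\psi^{(j)}\big(z+v(x+\mu y)\big)\in A,\qquad\text{where }\mu=\lambda/\psi^{(j)}(v).
\]
If $\psi^{(j)}=0$ and $\lambda\ne0$, then $\lambda=1$ because $\psi$ is monic, and the value is $y\in A$.

Next choose $a,b\in\F$ so that $v'=(av,b)$ satisfies (iii) at stage $j+1$. If $j+1=M$, any choice will do. Otherwise there are at most $p$ distinct non-zero truncations $\psi^{(j+1)}$. By (iii), each gives a non-zero linear form in $(a,b)$, and $p$ lines through the origin do not cover $\F^2$.

For $(x;y)\in\Omega_1(X)$, define
\[
B^{x,y}=\{u:(x+au,y+bu)\in\mathcal G\},\qquad Y^{x,y}=\{u:(x;y,u)\in\Omega_2(X)\}.
\]
Then (ii) holds at stage $j+1$ for $z'=(z+vx,y)$, $v'$ and $B^{x,y}$. It remains to choose $(x;y)$ so that (i) holds.

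Add to the tower the forms
\[
u\mapsto\tilde Q_h(x^iy^{i'}u^d)\qquad(i+i'+d=h,\ 1\le d<h\le s).
\]
There are $O(\sigma_d)$ of these in degree $d$. The set $Y^{x,y}$ is exactly the zero cell of the enlarged tower. Moreover, each $u\in Y^{x,y}_h$ satisfies $(x;y,u)\in\Omega_2(X_h)$, so that
\begin{equation}\label{eqLinkSize}
\sum_{(x;y)\in\Omega_1(X)}|Y^{x,y}_h|\le|\Omega_2(X_h)|.
\end{equation}
The map $(x;y,u)\mapsto(x+au;y+bu,u)$ permutes $\Omega_2(X)$. By Lemma \ref{lemSample}(i), we therefore have $u\in B^{x,y}$ for a proportion at least $2\beta_{j+1}$ of $\Omega_2(X)$. Hence
\begin{equation}\label{eqLinkMass}
\sum_{(x;y)\in\Omega_1(X)}\ \sum_{u\in Y^{x,y}}\big(1_{B^{x,y}}(u)-\beta_{j+1}\big)\ge\beta_{j+1}|\Omega_2(X)|.
\end{equation}
Comparing \eqref{eqSizes}, \eqref{eqLinkSize} and \eqref{eqLinkMass}, we find $(x;y)$ for which $Y^{x,y}$ is a certificate for $1_{B^{x,y}}-\beta_{j+1}$, with exponents $O(K+\sigma_h)$. Fix this pair and its tower, and advance $A$ to stage $j+1$ with $\beta=\beta_{j+1}$. Refine the other certificates by Lemma \ref{lemRefine}. This too is a move of cost $O(K)$.

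\smallskip
By (i) we always have $\beta<1$. So Case (I) occurs at most $2/\eps$ times for each colour at each stage, and there are at most $J$ moves in all. Lemma \ref{lemReg} therefore justifies every regularisation. The process must stop, and it can stop only when a colour reaches stage $M$.
\end{proof}

\appendix

\section{Obtaining a Polynomial Bound}\label{secApp}

\begin{proof}[Proof of Lemma \ref{lemReg}]
Consider any finite sequence of moves and cuts. Let $N_h$ be the larger of the total increase in $m_h$ and the total increase in $\kappa_h$, ignoring decreases. We show that $N_h\le L_h/2$ by downward induction on $h$.

Cuts do not contribute to $N_s$, and $\sigma_s=1$. So $N_s\le JK\le L/2$.

Let $h<s$. By induction, $\sigma_h\le pL_{h+1}$ at all times. A cut in layer $j$ removes a form of degree $j$, so there are at most $N_j$ such cuts. They contribute to $N_h$ only when $j>h$. Lemma \ref{lemCut} now gives
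\[
N_h\le JK\cdot pL_{h+1}+\sum_{j>h}L_jR_j^C\le\tfrac12R_{h+1}^D=\tfrac12L_h,
\]
provided that $D$ is large in terms of $p$.

Thus the size hypothesis of Lemma \ref{lemCut} always holds, and there are at most $\sum_hL_h$ cuts. Whenever the tower is not $L$-regular a further cut is available, so repeated cutting makes it $L$-regular.
\end{proof}

\end{document}
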